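\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The limit shape of weighted Bruhat chains]{Cycloids and the limit shape of weighted Bruhat chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal chains in the weak order on $S_n$ with Macdonald's weights, and those in the strong order with the code weights, have total weight $\binom n2!$. We determine what a typical chain looks like. For the weak order we compute the limiting trajectories of the wires, giving an analogue for Macdonald's identity of the Archimedean limit of random sorting networks. For the strong order we compute the limiting permuton at every rank. In particular, a permutation sampled from the Cauchy identity for Schubert polynomials fills the region under one arch of a cycloid. Morales, Pak, and Panova had conjectured a parabola.
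\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $N=\binom n2$, let $s_1,\dots,s_{n-1}$ be the simple transpositions of $S_n$, and let $w_0$ be its longest element. A reduced word $a_1\cdots a_N$ for $w_0$ gives a maximal chain $w^{(k)}=s_{a_k}\cdots s_{a_1}$ in the left weak order. We think of $w^{(k)}(i)$ as the position of the $i$-th \emph{wire} after $k$ steps. Macdonald's reduced word identity \cite{Macdonald} gives
\begin{equation}\label{eq:weak}
\sum_{a_1\cdots a_N}\ \prod_{k=1}^N a_k=N!.
\end{equation}
In the strong order, the \emph{code weight} of a cover $v\lessdot v\cdot(i\ j)$ with $i<j$ is $1+2\#\{i<k<j: v(k)>v(j)\}$. Gaetz and Gao \cite{duality,padded} used padded Schubert polynomials to prove, and then to generalize, the companion identity
\begin{equation}\label{eq:strong}
\sum_{\text{maximal chains}}\ \prod_{\text{covers}}(\text{code weight})=N!.
\end{equation}
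After division by $N!$, each identity defines a random maximal chain. We call these the \emph{Macdonald chain} and the \emph{code chain}. The purpose of this paper is to find their shapes as $n\to\infty$.

For uniformly random reduced words of $w_0$, the limiting trajectories are sine curves. This was conjectured by Angel, Holroyd, Romik, and Vir\'ag \cite{AHRV} and proved by Dauvergne \cite{Dauvergne}. Young \cite{Young} gave an efficient sampler for the Macdonald chain (see also \cite{BHY}), but as far as we know no formula for its limit has been published, even as a conjecture. The answer involves the following curves.

\begin{definition}\label{def:curves}
Put $\Phi(\psi)=\frac1\pi(\psi-\sin\psi\cos\psi)$. For $0\le z\le1$ and $0<\eta<1$, let $m=\sqrt{1-(1-z^2)\eta^2}$. For $\psi\in(0,\pi)$, define $\psi_z\in(0,\pi)$ by $\cot\psi_z=\frac zm\cot\psi$. In the $(\sigma,x)$-plane, let $\Gamma_{z,\eta}$ be the union of the arc
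\[
x=z^2\cos^2\psi+m^2\sin^2\psi,\qquad \sigma=\Phi(\psi)-\frac{xz}{m^3}\Phi(\psi_z)\qquad(0<\psi<\pi)
\]
and the segment $\sigma=1-xz/m^3$, $0\le x\le z^2$. Over $0<\sigma<1$ this is the graph of a function $x=X_z(\sigma,\eta)$ (Lemma \ref{lem:graph}). Set $X_{-z}(\sigma,\eta)=X_z(1-\sigma,\eta)$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $(w^{(k)})$ be the Macdonald chain and fix $t_1,\dots,t_d\in[0,1]$. As $n\to\infty$, the empirical measure of the $n$ points
\[
\tfrac1n\big(w^{(\lfloor t_1N\rfloor)}(i),\dots,w^{(\lfloor t_dN\rfloor)}(i)\big),\qquad 1\le i\le n,
\]
converges weakly, in probability, to the law of
\[
\big(X_{2t_1-1}(\sigma,\eta),\dots,X_{2t_d-1}(\sigma,\eta)\big),
\]
where $\sigma$ and $\eta$ are independent and uniform on $[0,1]$.
\end{theorem}

Write $\Upsilon_w=\Sch_w(1,\dots,1)$ for the principal specialization of the Schubert polynomial. The Cauchy identity gives $\sum_w\Upsilon_w\Upsilon_{ww_0}=2^N$, and so defines a probability measure on $S_n$. Morales, Pak, and Panova \cite[\S4.4]{MPP} sampled from this measure and conjectured that the permutation matrix has a parabolic frozen region. Theorem \ref{thm:cycloid} identifies the limit. Here we say that random permutations $w\in S_n$ \emph{converge} to a measure on $[0,1]^2$ if the empirical measure of the points $(i/n,w(i)/n)$ converges to it weakly, in probability.

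\begin{theorem}\label{thm:cycloid}
\leavevmode
\begin{enumerate}
\item If $k/N\to t$, then the element of rank $k$ in the code chain converges to the law of $(\sigma,X_{2t-1}(\sigma,\eta))$.
\item A permutation chosen with probability $2^{-N}\Upsilon_w\Upsilon_{ww_0}$ converges to the measure with density
\[
\frac{1}{2\sin\psi\,\sqrt{\sin^2\psi-x}}\qquad\text{at the point }(\Phi(\psi),x),\quad 0<x<\sin^2\psi,
\]
and density zero elsewhere. Its support is the region under the cycloid arch
\[
\Big(\frac{\phi-\sin\phi}{2\pi},\ \frac{1-\cos\phi}{2}\Big),\qquad 0\le\phi\le2\pi.
\]
\end{enumerate}
\end{theorem}

Thus the predicted frozen region exists, in the sense that it contains $o(n)$ entries, but its boundary is not a parabola. For related random permutations, weighted by a single Grothendieck or Schubert polynomial, see the theorems of \cite{MPPY} and the conjectures of \cite{APP}.

\begin{figure}[h]
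\centering
\begin{tikzpicture}[scale=3.6]
\draw (0,0) rectangle (1,1);
\foreach \h in {0.96,0.84,0.64,0.36}
 \draw[gray,domain=0:180,samples=70,variable=\p] plot ({\p/180-sin(2*\p)/6.2832},{\h*sin(\p)*sin(\p)});
\draw[very thick,domain=0:180,samples=70,variable=\p] plot ({\p/180-sin(2*\p)/6.2832},{sin(\p)*sin(\p)});
\node[below] at (0.5,0) {$\sigma$};
\node[left] at (0,0.5) {$x$};
\end{tikzpicture}
\caption{The boundary in Theorem \ref{thm:cycloid}(2), and the curves $\Gamma_{0,\eta}$ for $\eta=\frac15,\frac25,\frac35,\frac45$.}
\end{figure}

The main step toward these results is a computation of local velocities.

\begin{theorem}\label{thm:local}
Choose uniformly a sequence of $n$ decreasing words, possibly empty, whose concatenation is a reduced word for $w_0$, and fix $0<x<1$. Near the letter $\lfloor xn\rfloor$, the initial words of the sequence converge in law to a stationary process. In this process every wire has an asymptotic displacement per word, distributed as
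\[
1-x\,\frac{\sin\psi-\psi\cos\psi}{\sin^3\psi},\qquad \psi=\arccos\big(\sqrt{1-x}\,\cos\pi\theta\big),
\]
with $\theta$ uniform on $[0,1]$.
\end{theorem}

\begin{ex}
Some special cases are worth recording.
\begin{enumerate}
\item We have $X_{-1}=\sigma$ and $X_1=1-\sigma$, so $\sigma$ is the initial position of the wire.
\item At the middle rank, $X_0(\Phi(\psi),\eta)=(1-\eta^2)\sin^2\psi$.
\item As $\sigma\to0$, the wire waits at position $0$ until $t=\frac12$ and then follows the path $(2t-1)^2$.
\item As $x\to1$, the velocity in Theorem \ref{thm:local} is $\frac\pi2\sqrt{1-x}\,(\cos\pi\theta+o(1))$. This is the arcsine law of \cite{Dauvergne}, which is an input to our proof.
\end{enumerate}
\end{ex}

The analysis of uniform words rests on their invariance under rotation, and on the fact that their local limits differ only by a change of time scale. Macdonald's weights are not invariant under rotation. We get around this by replacing part of the chain with a pipe dream, whose local statistics turn out to be determinantal. The resulting local limits form a genuine one-parameter family. We find their velocities from a conservation law, which comes from the Yang--Baxter equation.

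Several tools are borrowed. The local use of the Edelman--Greene bijection is due to Angel, Dauvergne, Holroyd, and Vir\'ag \cite{ADHV} and to Gorin and Rahman \cite{GR}, who built on Petrov's kernel \cite{Petrov}. The passage from local velocities to global trajectories by counting crossings originates in \cite{DV,Dauvergne}. The principle that commuting evolutions have commuting Hamiltonians appears in \cite{BT,RS}.

Section \ref{sec:background} collects the results we quote. Section \ref{sec:local} contains the proof of Theorem \ref{thm:local}, and Theorems \ref{thm:main} and \ref{thm:cycloid} are derived in Section \ref{sec:global}.

\section{Background and definitions}\label{sec:background}

\subsection{The nilCoxeter algebra}
This algebra has generators $\uu_1,\dots,\uu_{n-1}$, subject to the braid and commutation relations and to $\uu_k^2=0$. It has a basis $\{\uu_w\}$ indexed by $S_n$. Let $\tr$ extract the coefficient of $\uu_{w_0}$, and let a bar denote the automorphism $\uu_k\mapsto\uu_{n-k}$. Checking on basis elements shows that
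\begin{equation}\label{eq:cyclic}
\tr(XY)=\tr(Y\bar X).
\end{equation}
Put
\[
\nabla=\sum_k k\uu_k,\qquad A_i(z)=(1+z\uu_{n-1})\cdots(1+z\uu_i),\qquad A(z)=A_1(z).
\]
Note that $A(z)^{-1}=\bar A(-z)$.

\begin{prop}[\cite{FS}]\label{prop:FS}
All the elements $A(z)$ and $\bar A(z')$ commute, and
\[
A_1(z)\cdots A_{n-1}(z)=e^{z\nabla}=\sum_w z^{\ell(w)}\Upsilon_w\uu_w.
\]
\end{prop}

Write $A(z)=A_i(z)A_i'(z)$, where $A'_i$ involves only letters less than $i$ and $A_n=1$. Since $A_i'$ commutes with $\uu_k$ for $k>i$, we have
\begin{equation}\label{eq:split}
A(z)^y=A_1(z)\cdots A_y(z)\,A'_1(z)\cdots A'_y(z),\qquad A(z)^n=e^{z\nabla}e^{z\bar\nabla}.
\end{equation}
For the second formula, observe that $A_1'\cdots A_n'$ is obtained from $A_1\cdots A_{n-1}$ by reversing all words and applying the bar.

We call $A(z)$ and $\bar A(z)$ \emph{rows} with parameter $z>0$. A term in the expansion of a product of rows picks a monotone word from each row. We call such a term a \emph{configuration}. It is \emph{reduced} if no two wires cross twice. We use two random reduced configurations.
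\begin{itemize}
\item In a \emph{product model} we are given exactly $n$ rows. A configuration has probability proportional to its contribution to the trace of their product.
\item In the \emph{triangle model} with parameter $0<z\le1$, a term $X$ of the product $A_1(z)\cdots A_{n-1}(z)$ has probability $2^{-N}\tr(e^{\nabla}Xe^{(1-z)\nabla})$.
\end{itemize}
Give the steps of the Macdonald chain increasing times in $[-1,1]$, by sorting $N$ independent uniform variables. By Proposition \ref{prop:FS}, the permutation effected between times $0$ and $z$ has the same law as the permutation effected by the triangle model.

\subsection{The Edelman--Greene bijection}
Let $\delta=(n-1,\dots,1,0)$, and call its box $(k,n-k)$ the $k$-th \emph{corner}. The content of the box $(i,j)$ is $j-i$.

\begin{prop}[\cite{EG}; see \cite{ADHV,GR} for locality]\label{prop:EG}
There is a bijection between reduced words $a_1\cdots a_N$ for $w_0$ and ways to remove the boxes of $\delta$ one at a time through partitions, with the following properties.
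\begin{enumerate}
\item We have $a_j>a_{j+1}$ exactly when box $j+1$ has larger content than box $j$.
\item The first $j$ letters depend only on the first $j$ boxes. They include $k$ exactly when these boxes include the $k$-th corner.
\item If they include neither $k$ nor $k'$, then their subword of letters between $k$ and $k'$ is determined by the order of removal of the boxes between these corners. The rule is independent of $n$ and of the location along the boundary.
\end{enumerate}
\end{prop}

To a product $Y$ of rows and inverse rows, associate a series $H_Y(u)$ multiplicatively by $A(z)\mapsto1+zu$ and $\bar A(z)\mapsto(1-zu)^{-1}$. Let $s_{\lambda/\nu}(Y)$ be the skew Schur function specialized by $\sum_j h_ju^j=H_Y(u)$. By (1), decreasing words correspond to vertical strips and increasing words to horizontal strips. It follows that, for rows $R_1,\dots,R_K$, the contribution to $\tr(R_1\cdots R_KY')$ of a given configuration of $R_1\cdots R_K$ is
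\begin{equation}\label{eq:EG}
\sum s_{\lambda^0/\lambda^1}(R_1)\cdots s_{\lambda^{K-1}/\lambda^K}(R_K)\,s_{\lambda^K}(Y').
\end{equation}
The sum is over the chains of strips $\delta=\lambda^0\supseteq\dots\supseteq\lambda^K$ that produce this configuration. This is a polynomial identity in the parameters, so $Y'$ may contain inverse rows.

\begin{prop}[\cite{ADHV,GR,DV,Dauvergne}]\label{prop:uniform}
Near the letter $\lfloor n/2\rfloor$, the first $\lfloor tn/2\rfloor$ letters of a uniform reduced word for $w_0$ converge in law to a stationary swap process on $\Z$, indexed by $t\geq 0$. Each letter occurs at rate $2/\pi$, and infinitely many letters in both directions are absent up to any fixed time. Each wire has an asymptotic velocity, distributed as $\frac\pi2\cos\pi\theta$ with $\theta$ uniform on $[0,1]$.
\end{prop}

These papers use $\lfloor tn\rfloor$ letters, which doubles the rate and the velocities.

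\subsection{Rank functions}
For a reduced configuration and $y\le y'$, let $h_{y,y'}(x,x')$ count the wires whose position is at most $x$ after $y$ rows and greater than $x'$ after $y'$ rows. This function is $1$-Lipschitz in each variable, and
\begin{equation}\label{eq:bounds}
0\le h_{y,y'}(x,x')-(x-x')_+\le y'-y.
\end{equation}
The middle expression decreases as $x$ and $x'$ move apart. For $y\le y'\le y''$,
\begin{equation}\label{eq:minplus}
h_{y,y''}(x,x'')=\min_{x'}\big(h_{y,y'}(x,x')+h_{y',y''}(x',x'')\big).
\end{equation}
The inequality $\le$ is clear. Wires running from positions $\le x$ to positions $\le x''$ never cross wires running from positions $>x$ to positions $>x''$, and an $x'$ separating these two families gives equality.

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

\subsection{Local limits}
Put $c(r)=r^2/(1+r^2)$. We examine a fixed number of rows $R_1,\dots,R_K$, following the $y$-th row, near the letter $k$. Here $y$ and $k$ depend on $n$.

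In a product model, assume that the parameters lie in a fixed finite set. Let $\zeta_1,\zeta_2,\dots$ list the parameters of the rows $A$ after the $y$-th and of the rows $\bar A$ up to the $y$-th. Assume that $k/n$ has a limit less than $1$, and that
\begin{equation}\label{eq:r-product}
\sum_i c(\zeta_ir_n)=n-k,\qquad r_n\to r\in(0,\infty).
\end{equation}
In the triangle model, assume that $(k/n,y/n)$ converges to a point of
\[
\Omega=\{(x,y):0\le y<x<1\}.
\]
Take $R_1=\dots=R_K=A(z)$, and let $r=\lim r_n$, where
\begin{equation}\label{eq:r-triangle}
n\,c(r_n)-y\,c(zr_n)=n-k.
\end{equation}
We will see that this equation has a unique positive solution, and that $r$ is a smooth function on $\Omega$.

\begin{prop}\label{prop:local}
In both cases the $K$ rows, centered at $k$, converge in law to a measure $\mu(R_1,\dots,R_K;r)$ on reduced configurations with letters in $\Z$. It has the following properties.
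\begin{enumerate}
\item It is invariant and mixing under shifts of the letters. Almost surely, infinitely many letters in both directions are absent.
\item It depends only on the types of the rows and on the products of their parameters with $r$, and it is continuous in these products. A given letter occurs in a row with parameter $z$ with probability $\frac2\pi\arctan(zr)$.
\item Forgetting the first or last row gives the measure for the remaining rows. Reversing time gives $\mu(\bar R_K,\dots,\bar R_1;r)$.
\item Exchanging consecutive rows $A(z),A(z')$ preserves the joint law of the other rows and of the permutation effected by these two. Given these data, between two absent letters every reduced factorization of this permutation into two decreasing words has positive probability.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a trace.} A \emph{pattern} is an event that prescribes two letters to be absent from the $K$ rows, and prescribes the configuration between them. Fix a pattern near $k$, and let $X$ be the sum of the terms of $R_1\cdots R_K$ that match it. We claim that its probability is
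\begin{equation}\label{eq:pattern}
\tr\big(X(R_1\cdots R_K)^{-1}Y\big)/\tr Y
\end{equation}
for a suitable $Y$. In a product model this follows from \eqref{eq:cyclic}, with $Y$ the product of the rows after the $y$-th and the bars of the others.

In the triangle model, let $X'$ be the sum of the matching terms of the product $A_1(z)\cdots A_{n-1}(z)$. The pattern involves only letters greater than $y+K$, so the rearrangement in \eqref{eq:split} gives $X'e^{-z\nabla}=A(z)^yXA(z)^{-y-K}$. By \eqref{eq:cyclic} and \eqref{eq:split},
\[
\tr(e^\nabla X'e^{(1-z)\nabla})=\tr\big(X'e^{-z\nabla}A(1)^n\big)=\tr\big(XA(z)^{-y-K}A(1)^n\bar A(z)^y\big).
\]
So \eqref{eq:pattern} holds with $Y=A(1)^n\bar A(z)^yA(z)^{-y}$.

In both cases $H_Y=D/B$, where $D$ is a product of exactly $n$ factors $1+\zeta u$ with $\zeta>0$, and $B$ is an even polynomial. Namely, in a product model each factor $\bar A(\zeta)$ of $Y$ contributes $1-\zeta^2u^2$ to $B$, and in the triangle model $B=(1-z^2u^2)^y$. Put $M(u)=D(u)D(-u)$ and $F=M/B$. In the two cases,
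\[
F(u)=\prod_i(1-\zeta_i^2u^2)\qquad\text{and}\qquad F(u)=\frac{(1-u^2)^n}{(1-z^2u^2)^y}.
\]

\emph{Step 2: the kernel.} By \eqref{eq:EG}, the quantity \eqref{eq:pattern} is the mass of a set of chains under a signed measure of total mass one. Encode a partition $\lambda$ by particles at the sites $\lambda_i+n-i$. For $\delta$ these are $0,2,\dots,2n-2$, and the $k$-th corner belongs to the particle at $2(n-k)$.

After $j$ strips are removed, no particle has moved more than $j$ steps. Hence runs of particles or holes near $2(n-k)$ have bounded length. A vertical strip moves nothing out of an empty site, and a horizontal strip moves nothing into or past an occupied site. So the occupied sites in a bounded window determine the chain near the $k$-th corner. By Proposition \ref{prop:EG}, they determine whether the pattern occurs.

By the Jacobi--Trudi formula, the weight of a chain is a product of determinants. Put $C_j=H_{R_1\cdots R_j}$. The Eynard--Mehta theorem \cite{BR}, an algebraic identity that needs no positivity, shows that the particles have determinantal correlations with kernel
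\[
\KK_n(i,p;j,q)=-\mathbf 1_{i<j}[u^{p-q}]\frac{C_j}{C_i}+[u^p]\frac{H_YP}{C_i}.
\]
Here $P$ is the unique polynomial of degree less than $n$ for which $H_YP$ and $u^qC_j$ have the same coefficients of $u^0,u^2,\dots,u^{2n-2}$.

We can write $P$ down. Let $p,q=2(n-k)+O(1)$, and let $f$ be the even part of $u^qC_jB$. For large $n$ this is a polynomial of degree less than $2n$, because $B$ cancels the poles of $C_j$ and $\deg F-2(n-k)\to\infty$. Let $U$ be $M$ times the sum of the principal parts of $2f/M$ at its positive poles. Then $U$ is a polynomial of degree less than $2n$, it is divisible by $D$, and $U(u)+U(-u)=2f(u)$. Hence $P=U/D$. By Cauchy's formula, the second term of $\KK_n$ is
\begin{equation}\label{eq:double}
\frac1{(2\pi\ii)^2}\oint du\int dv\;\frac{F(u)}{F(v)}\cdot\frac{v^q\big(C_j(v)+(-1)^qC_j(-v)\big)}{u^{p+1}C_i(u)\,(u-v)},
\end{equation}
where $u$ runs over a small circle about $0$, and $v$ runs down the imaginary axis, passing just to the right of this circle.

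\emph{Step 3: asymptotics.} Let $\hat F(u)=F(u)u^{-2(n-k)}$. In a product model, $\log|\hat F|$ is strictly convex in $\log|u|$ along the imaginary axis. By \eqref{eq:r-product} its minimum is at $\pm\ii r_n$. On the circle $|u|=r_n$, these are the only points where $|\hat F|$ is maximal.

In the triangle model put $\omega=u^2/(1-z^2u^2)$, so that
\[
\hat F=\big(1-(1-z^2)\omega\big)^n\,(1+z^2\omega)^{-(k-y)}\,\omega^{-(n-k)}.
\]
The imaginary axis corresponds to $-z^{-2}<\omega\le0$. There $\log|\hat F|$ has positive second derivative in $\log|\omega|$ and tends to infinity at both ends. Its unique minimum is given by \eqref{eq:r-triangle}. On the curve $|\omega|=\text{const}$ through $\pm\ii r_n$, these are again the only points where $|\hat F|$ is maximal. This curve surrounds $0$ but not $\pm1/z$.

In each case, enlarge the $u$-contour to the indicated curve. The only pole crossed is $u=v$. In the remaining double integral we may straighten the $v$-contour. Then $|\hat F(u)/\hat F(v)|\le1$, with exponential decay away from $\pm\ii r$, and with vanishing of order proportional to $n$ at $v=0$ and $v=\infty$. Since $1/|u-v|$ is locally integrable, this integral tends to zero. The residue gives $\KK_n\to\KK$, where
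\begin{equation}\label{eq:kernel}
\KK(i,p;j,q)=-\mathbf 1_{i<j}[u^{p-q}]\frac{C_j}{C_i}+\frac1{2\pi\ii}\int_{-\ii r}^{\ii r}\frac{C_j(v)+(-1)^qC_j(-v)}{C_i(v)}\,\frac{dv}{v^{p-q+1}},
\end{equation}
and the path passes just to the right of $0$. Every choice of $R_1,\dots,R_K$ and $r$ arises from a product model, by appending rows $A(1)$. So \eqref{eq:kernel} always defines a probability measure on particles.

This measure is invariant under shifts by $2$. It is mixing, because
\[
r^{p-q}\,\KK(i,p;j,q)=O(1/|p-q|).
\]
For $q>p$ this bound is immediate. For large $p-q$, move the path through the right half-plane onto the part $|v|\ge r$ of the imaginary axis. The only term with poles in the way is $C_j(v)/C_i(v)$ for $i<j$. Combine this term with the first term of \eqref{eq:kernel}, and use the left half-plane for it.

\emph{Step 4: absent letters.} We show that a given corner survives the $K$ rows with positive limiting probability. Work in a product model in which the next $K^2$ rows are $A(\eps)$. By continuity of \eqref{eq:kernel}, we may fix $\eps$ so that, with probability at least $\frac12$, these extra rows remove no box whose content is within $4(K+K^2)$ of that of the corner. The first $K$ rows remove at most $K^2$ boxes weakly northwest of the corner. On the above event, postpone the removal of these boxes, assigning one to each extra row in their original order. The result is again a chain of strips, and in it the corner survives $K$ rows. The weight changes by a bounded factor and the map has bounded fibers, which proves the claim.

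By mixing, infinitely many corners survive in both directions. Proposition \ref{prop:EG}(3) now turns the limiting particles into a configuration, which defines $\mu$. The patterns bounded by the nearest absent letters on the two sides of a fixed window are disjoint, and their limiting probabilities sum to one. This proves convergence in law, and (1).

Scaling and continuity in (2) follow from \eqref{eq:kernel}. For a first row $A(z)$, the probability of a letter is
\[
\KK(1,-1;1,-1)=\frac1{2\pi\ii}\int_{-\ii r}^{\ii r}\frac{2z\,dv}{1+zv}=\frac2\pi\arctan(zr).
\]
The other rows are covered by (3). To prove (3), use \eqref{eq:cyclic} in a product model, before or after reversing all words, and note that changing boundedly many terms of \eqref{eq:r-product} does not affect $r$. Finally, (4) holds in product models because the rows commute. The conditional probabilities there are proportional to the weights of the factorizations and do not depend on $n$, so (4) passes to the limit.
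\end{proof}

By (3), these measures extend to doubly infinite sequences of rows. Write $\mu_\rho$ for the measure with all rows equal to $A(z)$ and $zr=\rho$. It is stationary in space and time.

\subsection{Velocities}
Under $\mu_\rho$, let $\Delta_K$ be the displacement in $K$ rows of the wire starting at $0$. A decreasing word moves a wire at most one step to the right, so $\Delta_1\le1$. Each crossing moves one wire in each direction, so $\E\Delta_1=0$. Following this wire for one row preserves $\mu_\rho$, since a row acts bijectively on $\Z$. By Birkhoff's theorem, $\Delta_K/K$ converges almost surely and in $L^1$ to a \emph{velocity} $V\le1$, which is the same forward and backward in time. Define
\[
L(v;\rho)=\E(V-v)_+,\qquad J(\theta;\rho)=\inf_v\big(L(v;\rho)+\theta v\big)\quad(0\le\theta\le1).
\]
Thus $J$ is the flux carried by the fastest fraction $\theta$ of the wires. It is concave, $0\le J\le\theta$, and $\partial_\theta J$ is the decreasing quantile function of $V$. Conversely, $L(v)=\max_\theta(J(\theta)-\theta v)$. For rows $\bar A$, time reversal shows that the velocity is $-V$ and the flux is $J(1-\theta;\rho)$.

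The wires counted by $h_{0,K}(0,vK)$ start in an interval of length $O(K)$. All but $o(K)$ of the wires starting there have displacement within $o(K)$ of $K$ times their velocity. The spatial ergodic theorem therefore gives
\begin{equation}\label{eq:hK}
h_{0,K}(0,vK)/K\to L(v;\rho)\quad\text{in }L^1,\text{ locally uniformly in }v.
\end{equation}
The same argument applies if we count only wires with velocity in a Borel set $I$. The wire at $0$ is overtaken exactly $h_{0,K}(0,\Delta_K)\le K-\Delta_K$ times. Taking expectations, the density per site and row of crossings between two wires with velocities in $I$ equals
\begin{equation}\label{eq:crossings}
\E\big[(V-\tilde V)_+\,;\ V,\tilde V\in I\big],
\end{equation}
where $\tilde V$ is an independent copy of $V$. For $I=\R$ this expression is $2\int J\,d\theta$, so
\begin{equation}\label{eq:area}
\int_0^1J(\theta;\rho)\,d\theta=\frac1\pi\arctan\rho.
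\end{equation}

\begin{lemma}\label{lem:continuity}
The function $J(\,\cdot\,;\rho)$ depends continuously on $\rho$ in the uniform norm, and $J(\theta;\rho)/\rho\to\frac12\sin\pi\theta$ uniformly as $\rho\to0$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $L(v;\rho)=\inf_K\E(\Delta_K/K-v)_+$. Each term is continuous in $\rho$, so $L$ and $J$ are upper semicontinuous in $\rho$. Since $J$ is concave and its integral \eqref{eq:area} is continuous, the first assertion follows.

The flux of the velocity law in Proposition \ref{prop:uniform} is $\frac12\sin\pi\theta$, which has integral $1/\pi$. So the same argument proves the second assertion, once we know the following. With $t$ fixed and $K=\lfloor t/\rho\rfloor$, the expectation $\E(\Delta_K-b)_+$ tends to its analogue at time $t$ in Proposition \ref{prop:uniform}, for every integer $b$.

To see this, stop a uniform word after a $\operatorname{Binomial}(N,t/n)$ number of letters. The remaining partition is described by Step 2 above with $H_Y=e^{nu}$ and $C_1=e^{tu}$. Its kernel is $\sum_{a,b\ge0}\frac{(-t)^at^b}{a!\,b!}\Pi(p-a,q+b)$, where $\Pi$ is the kernel at time zero. For $\deg P<n$, the coefficient $[u^p]e^{nu}P$ is $n^p/p!$ times a polynomial in $p$ of degree less than $n$. Lagrange interpolation gives
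\[
\Pi(p,2j)=\frac{n^{p-2j}(2j)!}{p!}\prod_{\substack{0\le l<n\\ l\ne j}}\frac{p-2l}{2j-2l}\qquad(p\geq 0,\ 0\le j<n),
\]
and the other entries vanish. For $p,2j=n+O(1)$ this tends to $\sin(\pi d)/(\pi d)$, where $d=p/2-j$. For $p,q=n+O(1)$, comparison of the product with a ratio of binomial coefficients gives $|\Pi(p-a,q+b)|\le e^{O(a+b+1)}$. So the kernel tends to \eqref{eq:kernel} with $r=1$ and $C_i=C_j=e^{tv}$. This is also the limit as $\rho\to0$ of the kernel of $\mu_\rho$ after $K$ rows, for which $C_K=(1+\rho v)^K$.

The particles determine the numbers of boxes removed from the diagonals, up to a common additive constant. In the uniform limit these numbers have minimum zero and spatial mean $t/\pi$. In any subsequential limit as $\rho\to0$ they are nonnegative, and have mean at most $t/\pi$ by Proposition \ref{prop:local}(2). Hence the constant is zero, and the removed shapes converge. Given its shape, a connected component is divided uniformly into $K$ vertical strips, which as $K\to\infty$ becomes a uniform order of removal. So the words converge. Finally, $\E(\Delta_K-b)_+=\E h_{0,K}(0,b)$, and $h_{0,K}(0,b)$ is at most $|b|$ plus the number of occurrences of the letter $0$. The latter converges in law and in mean, which gives uniform integrability.
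\end{proof}

\begin{lemma}\label{lem:atoms}
The law of $V$ has no atoms. Equivalently, $J$ is strictly concave.
\end{lemma}

\begin{proof}
Suppose that $V=\alpha$ with probability $p>0$. By Lemma \ref{lem:continuity}, we can choose $\kappa>0$ so that all atoms of the velocity under $\mu_\kappa$ have mass less than $p/3$. Take $r=1$, with rows $A(\kappa)$ in the past and $A(\rho)$ in the future. Each wire has a past velocity $V^-$ and a future velocity $V$. These are monotonically coupled. Otherwise, by ergodicity, some wire would lie to the left of another with larger past velocity and smaller future velocity, and the two would cross twice. Hence there is an open interval $I$ such that $V^-\in I$ has probability greater than $p/3$ and forces $V=\alpha$. By \eqref{eq:crossings}, two wires with $V^-\in I$ almost surely do not cross in the first future row.

On the other hand, $V^-$ is not constant on the event $V^-\in I$. So by \eqref{eq:crossings}, two such wires do cross in the first future row with positive probability if the future begins with $A(\kappa),A(\rho)$. By Proposition \ref{prop:local}(4), the same is true if it begins with $A(\rho),A(\kappa)$. The joint law of the past and the first future row does not depend on later rows, so this is a contradiction.
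\end{proof}

\subsection{Rank functions at large scale}
From now on we divide positions, numbers of rows, and rank functions by $n$. In one of our models, consider a compact rectangle $I\times[y,y']$ made of finitely many horizontal slabs, with all rows in a slab of the same type and parameter. Suppose that $r_n$ converges uniformly on the rectangle to a positive continuous function. Let $L_{x,\tau}(v)$ be the function $L$ of the local limit at $(x,\tau)$.

\begin{prop}\label{prop:action}
If $x$ and $x'$ are at distance greater than $y'-y$ from the complement of $I$, then in probability
\[
h_{y,y'}(x,x')\longrightarrow\inf_\gamma\int_y^{y'}L_{\gamma(\tau),\tau}(\dot\gamma(\tau))\,d\tau,
\]
where $\gamma$ ranges over piecewise linear paths in $I$ from $x$ to $x'$.
\end{prop}

\begin{proof}
The local limits are ergodic. So in any box, the frequency of a cylinder event converges in probability to the average over the box of its limiting probability. By passing to subsequences and using Skorokhod's representation, we may work with a deterministic sequence of configurations for which all these frequencies converge, and for which the rank functions converge uniformly to a function $h$. We claim that within a slab
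\begin{equation}\label{eq:thin}
h_{\tau,\tau+\eps}(x,x+v\eps)=\eps L_{x,\tau}(v)+o(\eps),
\end{equation}
uniformly in $\tau$, in $v\in\R$, and in $x$ away from the ends of $I$.

Granting this, cut the rectangle into thin slabs and apply \eqref{eq:minplus}. By \eqref{eq:bounds}, optimal intermediate points stay within $y'-y$ of the interval between $x$ and $x'$. The function $L_{x,\tau}(v)-(-v)_+$ is continuous in each slab and tends to zero uniformly as $|v|\to\infty$. Therefore the right side of \eqref{eq:thin} is the integral of $L$ along a straight segment, up to $o(\eps)$, and the proposition follows.

It remains to prove \eqref{eq:thin}. By the monotonicity noted after \eqref{eq:bounds}, we may assume that $v$ is bounded. By time reversal, we may assume that the rows have type $A$. If the claim fails, a diagonal argument produces reduced configurations with $T\to\infty$ rows, and a value of $\rho$, with the following properties in unscaled coordinates. In every box with sides proportional to $T$, at distance $O(T)$ from the origin, cylinder frequencies tend to those of $\mu_\rho$. However, $h_{0,T}(0,vT)/T$ stays away from $L(v)=L(v;\rho)$ for some $v$.

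First, uniformly for bounded $a$ and $b$,
\begin{equation}\label{eq:upper}
h_{0,T}(aT,bT)\le T\,L(b-a)+o(T).
\end{equation}
Indeed, apply the inequality in \eqref{eq:minplus} to blocks of $K$ rows along the straight segment. Average over the $K$ offsets of the blocks, and over $\beta T$ horizontal translates of the segment, at a cost of $O(\beta T+K)$. Then let $T\to\infty$, use \eqref{eq:hK} as $K\to\infty$, and let $\beta\to0$.

Next choose a wire uniformly among those starting in a fixed interval of length proportional to $T$. Divide the rows into blocks of $K$ with a uniform offset, ignoring the incomplete blocks. Let $Kv_j$ be the displacement of the wire in block $j$, and let $Ko_j$ be the number of times it is overtaken there. Let $\bar v$ be the average of the $v_j$. By \eqref{eq:upper} and $L(v)-(-v)_+\to0$, the variable $\bar v$ is tight. So, off an event of arbitrarily small probability, the wire stays within $O(T)$ of the origin. Off this event, the law of its location at the start of a uniform block $j$ is at most a constant times the uniform law on a box.

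Let $T\to\infty$ and then $K\to\infty$. By \eqref{eq:hK}, $L(v_j)-o_j\to0$ in probability. Also $L(v_j)-o_j\le1$, since $o_j\ge(-v_j)_+$. Because the configuration is reduced, the total number of times the wire is overtaken is the rank function at its endpoints. By \eqref{eq:upper}, the average of the $o_j$ is thus at most $L(\bar v)+o(1)$. Hence the average over $j$ of the nonnegative quantities
\[
L(v_j)-L(\bar v)-L'(\bar v)(v_j-\bar v)
\]
tends to zero in probability. In any limit of the pair $(v_j,\bar v)$, the function $L$ is affine between the two coordinates, so $V$ has no mass between them. The law of the first coordinate is absolutely continuous with respect to that of $V$. By Lemma \ref{lem:atoms}, it almost surely avoids the closures of the countably many gaps in the support of $V$. We conclude that $v_j-\bar v\to0$ in probability.

Consequently, for the wire through a uniform point of any box, $\bar v$ converges in law to $V$. Apply this to boxes within the first $\beta T$ rows. In these rows at most $2\beta T$ wires pass any given position, so only a fraction $O(\sqrt\beta)$ of the wires move farther than $\sqrt\beta\,T$. Letting $\beta\to0$, we see that the starting point and $\bar v$ become independent, with $\bar v$ distributed as $V$. Therefore
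\[
h_{0,T}(0,vT)/T\to\int_{-\infty}^0\mathbb P(a+V>v)\,da=L(v),
\]
which is the desired contradiction.
\end{proof}

\subsection{The conservation law}
For $E>0$ put
\[
g(E,\theta)=\int_0^\theta\frac{E^2\,d\phi}{E^2+\sin^2\pi\phi}.
\]
Let $\eta=E/\sqrt{1+E^2}$, and define $\psi\in(0,\pi)$ by $\cot\psi=\eta\cot\pi\theta$. Differentiation shows that
\begin{equation}\label{eq:g}
g=\eta\psi/\pi,\qquad \partial_\eta g=\Phi(\psi).
\end{equation}

\begin{prop}\label{prop:flux}
We have $J(\theta;\rho)=g(\rho\sin\pi\theta,\theta)$.
\end{prop}

\begin{proof}
Fix $\kappa>0$. Consider product models with $n/2$ rows $A(1)$, $n/4$ rows $A(\kappa)$, and $n/4$ rows $\bar A(\kappa)$, in various orders. After $yn$, $\eps_1n$, and $\eps_2n$ rows of these three kinds, \eqref{eq:r-product} reads
\begin{equation}\label{eq:r-mixed}
x=1-(\tfrac12-y)\,c(r)-(\tfrac14-\eps_1+\eps_2)\,c(\kappa r).
\end{equation}
Write $r(x,y)$ for the solution when $\eps_1=\eps_2$. The point is that it does not depend on their common value.

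Put $G(\theta;\rho)=J(\theta;\rho)+J(1-\theta;\rho)$, which is strictly concave and symmetric about $\frac12$. Fix $E>0$. On the open set of $r$ where $G(\frac12;\kappa r)>\kappa E$, let $\Theta(r)$ be the solution of
\[
G(\Theta;\kappa r)=\kappa E
\]
on a chosen side of $\frac12$. It is continuous. We will show that on this set
\begin{equation}\label{eq:conservation}
\frac{d}{dr}\big(J(\Theta(r);r)-c(r)\Theta(r)\big)=-\Theta(r)\,c'(r).
\end{equation}

Fix $r_*=r(x_*,0)$ in this set and a small interval $I$ about $x_*$. Choose $\varphi_0$ on $I$ with $-\varphi_0'(x)=\Theta(r(x,0))$. A sequence of slabs acts on functions on $I$ by sending $\varphi$ to $x'\mapsto\inf_x(\varphi(x)+h(x,x'))$, where $h$ is the infimum in Proposition \ref{prop:action}. These operators are monotone, commute with adding constants, and produce functions with slopes in $[-1,0]$. Let $S_y$ be the operator for the first $yn$ rows $A(1)$. Let $T^y_\eps$ be the operator for $\eps n$ rows $A(\kappa)$ followed by $\eps n$ rows $\bar A(\kappa)$, placed after $yn$ rows $A(1)$. For small $y$ and $\eps$,
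\begin{equation}\label{eq:commute}
T^y_\eps S_y\varphi_0=S_yT^0_\eps\varphi_0\qquad\text{near }x_*.
\end{equation}
Indeed, by \eqref{eq:r-mixed} the operator $S_y$ is the same in both orders. The slopes of $\varphi_0$ lie in a compact subset of $(-1,0)$, so only starting points at distance $O(y+\eps)$ matter. For such points the two composite kernels agree by Proposition \ref{prop:action}, because the rows commute and the total permutation has the same law in both orders.

Suppose that $\varphi$ has slopes in $[-1,0]$. In applying a slab of thickness $\eps$ to $\varphi$, we may restrict to starting points at distance at most $b\eps$, with an error that is an arbitrarily small multiple of $\eps$ when $b$ is large. This is because $L(v)-(-v)_+\to0$. Hence, if $\varphi'(x)=-\theta$, the slab adds $\eps$ times its flux at $\theta$ to $\varphi$ throughout an $O(\eps)$-neighborhood of $x$, up to $o(\eps)$. In particular,
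\begin{equation}\label{eq:generator}
T^y_\eps\varphi(x)=\varphi(x)+\eps\,G(\theta;\kappa r(x,y))+o(\eps).
\end{equation}
For the $C^1$ function $\varphi_0$ this gives $T^0_\eps\varphi_0=\varphi_0+\eps\kappa E+o(\eps)$, locally uniformly. By \eqref{eq:commute}, the function $\varphi_y=S_y\varphi_0$ satisfies
\[
T^y_\eps\varphi_y=\varphi_y+\eps\kappa E+o(\eps)\qquad\text{near }x_*.
\]
By \eqref{eq:generator}, $-\varphi_y'$ is almost everywhere equal to $\Theta(r(x,y))$ or to $1-\Theta(r(x,y))$.

The function $\varphi_y+x/2$ has no local minimum near $x_*$. At such a point, comparison with a line of slope $-\frac12$ would give $G(\frac12;\kappa r)\le\kappa E$. So this function is unimodal. For small $y$ it is uniformly close to the strictly monotone function $\varphi_0+x/2$. It is therefore monotone in the same direction on a smaller interval about $x_*$, and there $-\partial_x\varphi_y=\Theta$. Applying the same first order expansion to rows $A(1)$, we obtain
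\[
d\varphi=-\Theta\,dx+J(\Theta;r)\,dy.
\]
Use $(r,y)$ as coordinates, so that $x=x_0(r)+y\,c(r)$ by \eqref{eq:r-mixed}. Then $\varphi$ is affine in $y$ with coefficient $J-c\Theta$, while $\partial_r\varphi=-\Theta\,(x_0'+yc')$. Comparing coefficients of $y$ proves \eqref{eq:conservation}.

Now let $\kappa\to0$ in the integrated form of \eqref{eq:conservation}. By Lemma \ref{lem:continuity}, $\Theta(r)$ converges for $r>E$ to a solution of $r\sin\pi\Theta=E$. Along both branches of this curve we therefore have
\[
dJ=c(r)\,d\Theta=\frac{E^2\,d\Theta}{E^2+\sin^2\pi\Theta}.
\]
On the branch $\Theta<\frac12$ the constant of integration is zero, since $0\le J\le\Theta\to0$ as $r\to\infty$. The branches meet at $r=E$, where $J$ is continuous. Hence $J=g(E,\Theta)$ on both.
\end{proof}

\begin{remark}
Proposition \ref{prop:flux} gives $G=E/\sqrt{1+E^2}$ with $E=\rho\sin\pi\theta$. The integral of this over $\theta$ is $\frac2\pi\arctan\rho$, in agreement with \eqref{eq:area}.
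\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:local}]
When $E=\rho\sin\pi\theta$, the angle in \eqref{eq:g} satisfies
\[
\cos\psi=\frac{\rho\cos\pi\theta}{\sqrt{1+\rho^2}},\qquad 1+E^2=(1+\rho^2)\sin^2\psi.
\]
Proposition \ref{prop:flux} and \eqref{eq:g} then give
\begin{equation}\label{eq:velocity}
\partial_\theta J=c(\rho)+\frac{\pi\Phi(\psi)\cot\psi}{1+E^2}=1-\frac{\sin\psi-\psi\cos\psi}{(1+\rho^2)\sin^3\psi}.
\end{equation}
The theorem concerns the product model $A(1)^n$ at $y=0$. By Proposition \ref{prop:local} its local limit is $\mu_\rho$ with $1/(1+\rho^2)=x$, and \eqref{eq:velocity} is the stated formula.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:cycloid}}\label{sec:global}

We first check that Definition \ref{def:curves} makes sense.

\begin{lemma}\label{lem:graph}
For each $\sigma\in(0,1)$ there is exactly one $x$ with $(\sigma,x)\in\Gamma_{z,\eta}$.
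\end{lemma}

\begin{proof}
For $z=0$ this holds because $\Phi$ is increasing. For $z=1$ the curve is the segment $\sigma=1-x$. Otherwise, along the arc we have $d\psi_z/d\psi=zm/x$ and $\sin^2\psi_z=m^2\sin^2\psi/x$. These give
\[
\frac{d\sigma}{d\psi}=\frac{2(m^2-z^2)}{\pi m^2}\,\sin^2\psi\,(1-\psi_z\cot\psi_z)>0.
\]
The arc runs from $(0,z^2)$ to $(1-z^3/m^3,z^2)$, and the segment continues from there to $(1,0)$.
\end{proof}

Fix $0<z\le1$ and consider the triangle model. On $\Omega$, equation \eqref{eq:r-triangle} becomes
\begin{equation}\label{eq:r-limit}
x-y+\frac{y}{1+z^2r^2}=\frac1{1+r^2}.
\end{equation}
Let $\mathcal H(x,\theta,y)=J(\theta;z\,r(x,y))$, and consider the flow
\begin{equation}\label{eq:flow}
\frac{dx}{dy}=\partial_\theta\mathcal H,\qquad\frac{d\theta}{dy}=-\partial_x\mathcal H.
\end{equation}
The function $\mathcal H$ is smooth for $(x,y)\in\Omega$ and $0<\theta<1$. By \eqref{eq:velocity} we have $\partial_\theta\mathcal H<1$ and $\partial_\theta^2\mathcal H<0$, because $(1-\psi\cot\psi)/\psi^2$ and $\psi^2/\sin^2\psi$ are power series in $\psi^2$ with positive coefficients.

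\begin{lemma}\label{lem:flow}
There is an area-preserving bijection $(x,\theta)\mapsto(\sigma,\eta)$ of $(0,1)^2$ with $x=X_0(\sigma,\eta)$. It is independent of $z$, and it turns $\theta\mapsto1-\theta$ into $\sigma\mapsto1-\sigma$. The solution of \eqref{eq:flow} starting from $(x,\theta)$ at $y=0$ reaches the diagonal $x=y$ at time $X_z(\sigma,\eta)$.
\end{lemma}

\begin{proof}
For $E>0$, on either branch of $r(x,y)\sin\pi\theta=E$, define
\[
W(x,y,E)=(x-1)\theta+g(E,\theta)-y\,g(zE,\theta).
\]
The partial derivative of the right side in $\theta$ is $x-1+c(r)-y\,c(zr)$, which vanishes by \eqref{eq:r-limit}. Hence $\partial_xW=\theta$ and $\partial_yW=-\mathcal H$, so $W$ is a complete integral of the Hamilton--Jacobi equation. By Jacobi's theorem, $\eta=E/\sqrt{1+E^2}$ and $\sigma=\partial_\eta W$ are constant along \eqref{eq:flow}. We have $zE/\sqrt{1+z^2E^2}=z\eta/m$, whose derivative in $\eta$ is $z/m^3$. So \eqref{eq:g} gives
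\begin{equation}\label{eq:sigma}
\sigma=\Phi(\psi)-\frac{yz}{m^3}\Phi(\psi_z).
\end{equation}
Both $\eta$ and $\sigma$ are smooth functions of $(x,\theta,y)$, so they are also conserved across $\theta=\frac12$. From $\cot\psi=\eta\cot\pi\theta$ we also get
\begin{equation}\label{eq:r-psi}
\frac1{1+r^2}=(1-\eta^2)\sin^2\psi.
\end{equation}

At $y=0$, each of the maps $(x,\theta)\mapsto(E,\theta)\mapsto(\eta,\psi)\mapsto(\sigma,\eta)$ is bijective. The composite preserves area, since $dW=\theta\,dx+\sigma\,d\eta$. Equations \eqref{eq:r-limit}, \eqref{eq:sigma}, and \eqref{eq:r-psi} give $x=X_0(\sigma,\eta)$ and the stated symmetry.

Along a solution, $x-y$ decreases. While it is bounded below, $r$ is bounded above by \eqref{eq:r-limit} and below by $E$, and $1-x\ge(1-y)c(E)$. So the solution remains in a compact part of the domain, and it continues until $x-y\to0$ at some time $y_*$. Let $\theta_*$ be a limit point of $\theta$ there. We cannot have $\theta_*=0$, since $\sigma>0$. If $0<\theta_*<1$, then \eqref{eq:r-limit} and \eqref{eq:r-psi} give
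\[
y_*=\frac{1+z^2r^2}{1+r^2}=z^2\cos^2\psi+m^2\sin^2\psi.
\]
If $\theta_*=1$, then $r\to\infty$, so $y_*\le z^2$ by \eqref{eq:r-limit}, and $\sigma=1-y_*z/m^3$. In both cases $(\sigma,y_*)\in\Gamma_{z,\eta}$.
\end{proof}

To apply this we need a consequence of reducedness. Take a subsequential limit of the empirical law of the wires, observed at a countable set of times, and let $(Z_y)$ be a sample from it. Each $Z_y$ is uniform on $[0,1]$.

\begin{lemma}\label{lem:rank}
For each time $y$ there is, on an extension of the probability space, a uniform variable $\theta_y$ independent of $Z_y$ with the following property. Given $Z_y$, all later positions are nonincreasing functions of $\theta_y$, and all earlier positions are nondecreasing functions of $\theta_y$.
\end{lemma}

\begin{proof}
For another time $y'$, put $Z'_{y'}=Z_{y'}$ if $y'>y$ and $Z'_{y'}=-Z_{y'}$ if $y'<y$. Consider the two families of wires
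\[
\{Z'_{y_1}<a,\ Z'_{y_2}>b\}\qquad\text{and}\qquad\{Z'_{y_1}>a,\ Z'_{y_2}<b\}.
\]
Since no two wires cross twice, one family lies entirely to the left of the other at time $y$. So for almost every value of $Z_y$, at most one of them has positive conditional probability. As this holds for all rational $a$ and $b$, the variables $Z'_{y'}$ are conditionally comonotone, which is the assertion.
\end{proof}

\begin{lemma}\label{lem:exit}
In the triangle model, observed at all rational times in $[0,1]$, almost every subsequential limit satisfies $Z_1=X_z(\sigma,\eta)$, where $(\sigma,\eta)$ corresponds to $(Z_0,\theta_0)$.
\end{lemma}

\begin{proof}
Fix a compact part of the domain of \eqref{eq:flow}. Consider a solution in it from $(x,\theta)$ at time $y$ to $(x',\theta')$ at time $y'$, with $y'-y$ small. We claim that it attains the infimum in Proposition \ref{prop:action}. For a short time, the equation $\partial_y\varphi=\mathcal H(x,-\partial_x\varphi,y)$ has a smooth local solution whose initial data are linear with slope $-\theta$. We have
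\[
L(v)\ge\mathcal H(x,-\partial_x\varphi,y)+v\,\partial_x\varphi,
\]
with equality along characteristics. So the integral of $L$ along any path is at least the increment of $\varphi$, with equality for our solution. This proves the claim.

Since $\partial_\theta^2\mathcal H<0$, the endpoint $x'$ has negative derivative in $\theta$ for such short times. Thus the limiting rank function is locally the classical action, and
\[
\partial_xh_{y,y'}(x,x')=\theta,\qquad-\partial_{x'}h_{y,y'}(x,x')=\theta'.
\]
These derivatives are the conditional probabilities $\mathbb P(Z_{y'}>x'\mid Z_y=x)$ and $\mathbb P(Z_y\le x\mid Z_{y'}=x')$. By Lemma \ref{lem:rank}, it follows that $(Z_y,\theta_y)=(x,\theta)$ implies $(Z_{y'},\theta_{y'})=(x',\theta')$, almost surely. Iterating, and exhausting the domain by compact sets, we see that almost every wire follows \eqref{eq:flow} up to the time $y_*=X_z(\sigma,\eta)$ of Lemma \ref{lem:flow}.

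The row $A_i$ uses only letters that are at least $i$. So from then on the wire stays at positions at least $y_*$, and it is permanently at rest once $Z_y<y$. For rational $y>y_*$ we have $Z_y\le y$, since $Z_y-y$ is nonincreasing, and $Z_y=y$ has probability zero. Hence $Z_1=y_*$.
\end{proof}

We can now finish the proofs.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Give the steps of the chain times in $[-1,1]$, as in Section \ref{sec:background}. The number of steps before time $2t-1$ is $tN+o(n^2)$ in probability, and each step moves two wires by one position. So it suffices to study the positions at finitely many fixed times $z$, which we may assume include $0$.

Let $(Z_z)$ be a sample from a subsequential limit. Apply Lemma \ref{lem:rank} at time $0$, and let $(\sigma,\eta)$ correspond to $(Z_0,\theta_0)$. By Lemma \ref{lem:flow}, this pair is uniform on the unit square and $Z_0=X_0(\sigma,\eta)$. For $z>0$, the law of $(Z_0,Z_z)$ is that of the initial and final positions in the triangle model. A nonincreasing function of a uniform variable is determined by its law, so Lemma \ref{lem:exit} gives $Z_z=X_z(\sigma,\eta)$.

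Reversing a reduced word for $w_0$ preserves its weight, so $(Z_0,Z_{-z})$ has this same law. As $Z_{-z}$ is nondecreasing in $\theta_0$, it is obtained by replacing $\theta_0$ with $1-\theta_0$. Thus $Z_{-z}=X_z(1-\sigma,\eta)=X_{-z}(\sigma,\eta)$. All subsequential limits are the same deterministic measure, which proves convergence in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycloid}]
By Proposition \ref{prop:FS} and $\Upsilon_v=\Upsilon_{v^{-1}}$, the element of rank $k$ in the Macdonald chain equals a given $w$ of length $k$ with probability
\begin{equation}\label{eq:marginal}
\Upsilon_w\Upsilon_{ww_0}\Big/\binom Nk.
\end{equation}
We check that the same holds for the code chain. The padded Schubert polynomial is the homogenization of $\Sch_w$ to degree $n-i$ in each pair of variables $x_i,y_i$. By \cite{duality}, the matrix of $\Delta=\sum_i x_i\,\partial/\partial y_i$ in this basis is given by the code weights, and the chains from $w$ to $w_0$ have total weight $(N-k)!\,\Upsilon_w$. Also $e^\Delta\prod y_i^{n-i}=\prod(x_i+y_i)^{n-i}$, and the Cauchy identity \cite{Macdonald} gives
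\[
\prod_i(x_i+1)^{n-i}=\sum_w\Upsilon_{ww_0}\Sch_w(x).
\]
So the chains from the identity to $w$ have total weight $k!\,\Upsilon_{ww_0}$, which proves \eqref{eq:marginal} for the code chain. Part (1) now follows from Theorem \ref{thm:main} with $t_1=0$ and $t_2=t$.

By \eqref{eq:marginal}, the measure in part (2) is the law of $w^{(k)}$ for an independent $k\sim\operatorname{Binomial}(N,\frac12)$. Its limit is therefore the law of $(\sigma,X_0(\sigma,\eta))$. Given $\sigma=\Phi(\psi)$, the variable $X_0=(1-\eta^2)\sin^2\psi$ has the stated density, and the boundary of the support is obtained by putting $\phi=2\psi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APP} D. Anderson, G. Panova, and L. Petrov, \emph{Computation and sampling for Schubert specializations}, arXiv:2603.20104.

\bibitem{ADHV} O. Angel, D. Dauvergne, A. E. Holroyd, and B. Vir\'ag, \emph{The local limit of random sorting networks}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{55} (2019).

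\bibitem{AHRV} O. Angel, A. E. Holroyd, D. Romik, and B. Vir\'ag, \emph{Random sorting networks}, Adv. Math. \textbf{215} (2007).

\bibitem{BT} G. Barles and A. Tourin, \emph{Commutation properties of semigroups for first-order Hamilton--Jacobi equations and application to multi-time equations}, Indiana Univ. Math. J. \textbf{50} (2001).

\bibitem{BHY} S. Billey, A. E. Holroyd, and B. Young, \emph{A bijective proof of Macdonald's reduced word formula}, Algebr. Comb. \textbf{2} (2019).

\bibitem{BR} A. Borodin and E. M. Rains, \emph{Eynard--Mehta theorem, Schur process, and their Pfaffian analogs}, J. Stat. Phys. \textbf{121} (2005).

\bibitem{Dauvergne} D. Dauvergne, \emph{The Archimedean limit of random sorting networks}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem{DV} D. Dauvergne and B. Vir\'ag, \emph{Circular support in random sorting networks}, Trans. Amer. Math. Soc. \textbf{373} (2020).

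\bibitem{EG} P. Edelman and C. Greene, \emph{Balanced tableaux}, Adv. Math. \textbf{63} (1987).

\bibitem{FS} S. Fomin and R. P. Stanley, \emph{Schubert polynomials and the nilCoxeter algebra}, Adv. Math. \textbf{103} (1994).

\bibitem{duality} C. Gaetz and Y. Gao, \emph{A combinatorial duality between the weak and strong Bruhat orders}, J. Combin. Theory Ser. A \textbf{171} (2020).

\bibitem{padded} C. Gaetz and Y. Gao, \emph{Padded Schubert polynomials and weighted enumeration of Bruhat chains}, arXiv:1905.00047.

\bibitem{GR} V. Gorin and M. Rahman, \emph{Random sorting networks: local statistics via random matrix laws}, Probab. Theory Related Fields \textbf{175} (2019).

\bibitem{Macdonald} I. G. Macdonald, \emph{Notes on Schubert polynomials}, LaCIM, Universit\'e du Qu\'ebec \`a Montr\'eal, 1991.

\bibitem{MPP} A. H. Morales, I. Pak, and G. Panova, \emph{Asymptotics of principal evaluations of Schubert polynomials for layered permutations}, Proc. Amer. Math. Soc. \textbf{147} (2019); arXiv:1805.04341.

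\bibitem{MPPY} A. H. Morales, G. Panova, L. Petrov, and D. Yeliussizov, \emph{Grothendieck shenanigans: permutons from pipe dreams via integrable probability}, arXiv:2407.21653.

\bibitem{Petrov} L. Petrov, \emph{Asymptotics of random lozenge tilings via Gelfand--Tsetlin schemes}, Probab. Theory Related Fields \textbf{160} (2014).

\bibitem{RS} N. Reshetikhin and A. Sridhar, \emph{Integrability of limit shapes of the six vertex model}, Comm. Math. Phys. \textbf{356} (2017).

\bibitem{Young} B. Young, \emph{A Markov growth process for Macdonald's distribution on reduced words}, arXiv:1409.7714.

\end{thebibliography}

\end{document}
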